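\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\pr}{\operatorname{pr}}

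\newtheorem{innerq}{Theorem}
\newenvironment{quoted}[1]{\renewcommand\theinnerq{#1}\innerq}{\endinnerq}
\newtheorem{innerm}{Main theorem}
\newenvironment{mainthm}[1]{\renewcommand\theinnerm{#1}\innerm}{\endinnerm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[On the local monodromy of compatible systems]{On the local monodromy of compatible systems with values in a semisimple group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth curve over a finite field of characteristic $p$ and $G$ a connected semisimple group. A Zariski dense $\ell$-adic $G$-local system on $X$ has companions at all primes different from $p$. We prove that, at every puncture of $X$, the Frobenius semisimple Weil--Deligne representations of these companions are conjugate in $G$, and not only in each linear representation of $G$ (Theorem \ref{thm1}). No condition is imposed on $G$, on $p$, or on the ramification. This confirms an expectation of Xu and Yi for all $\ell\neq p$. The proof places invariants of the local monodromy in the intersection form of a singular surface, and shows that the discriminant of this form comes from the field of Frobenius traces.
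\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Local monodromy of companions}
Let $X$ be a smooth geometrically connected curve over a finite field $k=\F_q$ of characteristic $p$, with smooth compactification $\overline X$. A compatible system on $X$ is defined by a condition at the points of $X$. It is natural to ask whether the compatibility persists at the points of $\overline X\setminus X$. For linear representations this is a theorem of Deligne. We treat representations with values in an arbitrary connected semisimple group.

Write $\cL$ for the set of embeddings $\lambda:\Qb\to\Qb_\ell$, where $\ell$ runs through the primes different from $p$. For a number field $E\subset\Qb$, let $E_\lambda$ be the closure of $\lambda(E)$. We view $\Qb$ inside $\C$ and extend each $\lambda$ to an isomorphism $\C\cong\Qb_\ell$. Objects attached to different $\lambda$ are compared through these isomorphisms.

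Let $H$ be a linear algebraic group over $\Qb$ whose identity component $H^\circ$ is semisimple. A \emph{dense $H$-compatible system} on $X$ is a family of continuous homomorphisms
\[
\rho_\bullet=\{\rho_\lambda:\pi_1(X)\to H(\Qb_\ell)\}_{\lambda\in\cL}
\]
with two properties. The image of $\pi_1(X_{\bar k})$ under each $\rho_\lambda$ is Zariski dense. At each closed point of $X$, the semisimple part of the image of Frobenius is conjugate to an element of $H(\Qb)$ that does not depend on $\lambda$.

\begin{quoted}{A}[Lafforgue \cite{La02}, Chin \cite{Ch04}; see \cite{BHKT19,Dr18}]\label{LC}\leavevmode
\begin{enumerate}[(i)]
\item If $G$ is connected semisimple, every continuous homomorphism $\pi_1(X)\to G(\Qb_\ell)$ with Zariski dense image belongs to a dense $G$-compatible system.
\item The sheaves attached to a dense $H$-compatible system and a representation of $H$ are pure of weight $0$, and their Frobenius traces generate a number field.
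\end{enumerate}
\end{quoted}

Let $x$ be a closed point of $\overline X$, with Weil group $W$ and inertia group $I$. The restriction of $\rho_\lambda$ to $W$ gives an $H$-valued Weil--Deligne representation $(r_\lambda,N_\lambda)$. Up to conjugacy, its Frobenius semisimplification $(r_\lambda^{\mathrm{ss}},N_\lambda)$ is equivalent to a \emph{parameter} $\varphi_\lambda:W\times\SL_2\to H$, where
\begin{equation}\label{param}
r_\lambda^{\mathrm{ss}}(w)=\varphi_\lambda\bigl(w,\operatorname{diag}(|w|^{1/2},|w|^{-1/2})\bigr),\qquad
N_\lambda=d\varphi_\lambda\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right);
\end{equation}
see \cite[\S2]{GR10}.

\begin{quoted}{B}[Deligne {\cite[Thm.~9.8]{De73}, \cite[Thm.~1.8.4]{De80}}]\label{Del}\leavevmode
\begin{enumerate}[(i)]
\item For every representation $\xi$ of $H$, the isomorphism class of $\xi\circ\varphi_\lambda$ is defined over $\Qb$ and independent of $\lambda$.
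\item In every such representation, the $i$th graded piece of the monodromy filtration is pure of weight $i$. Equivalently, $\varphi_\lambda(W)$ is relatively compact in $H(\C)$.
\end{enumerate}
\end{quoted}

Thus the homomorphisms $\varphi_\lambda$ are \emph{element-conjugate} in the sense of Larsen \cite{Lar94,Lar96}. For $\SL_n$, $\mathrm{Sp}_{2n}$, $\SO_{2n+1}$ and $G_2$ this implies that they are conjugate. It does not for $\SO_{2n}$ with $n\geq3$, for most spin groups, or for the other exceptional groups. Here is a standard example. Suppose $q\equiv1\bmod 4$, and let $(\chi_1,\chi_2):W\to\mu_4\times\mu_4$ be surjective. The two homomorphisms
\begin{equation}\label{example}
(\chi_1,\chi_2,(\chi_1\chi_2)^{\pm1}):W\to\SO_2^3\subset\SO_6
\end{equation}
have the same character in every representation of $\SO_6$, because each element of their images has an eigenvalue $\pm1$. They are not conjugate in $\SO_6$, because their centralizer in $\OO_6$ is $\SO_2^3$.

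Xu and Yi \cite[Remark 5.1.12]{XY26} expect that the Weil--Deligne representations of $G$-valued companions are nevertheless conjugate in $G$. They were led to this by their proof of the physical rigidity of Kloosterman sheaves, which compares local monodromy across companions. Drinfeld's construction of a pro-semisimple fundamental group independent of $\ell$ \cite{Dr18} does not treat ramification. When $\rho_\bullet$ comes from a cusp form, the expectation follows for $\ell\ne p$ by combining \cite{GL17}, \cite{LH23} and \cite{Sc25}. This does not cover a general $\rho_\bullet$: the potential automorphy theorem of \cite{BHKT19} is for unramified local systems. Over number fields, Kisin and Zhou \cite{KZ25} prove the analogous statement for the Mumford--Tate group of a semistable abelian variety, where inertia acts unipotently.

\subsection{The results of the paper}
We prove the expectation for all primes $\ell\neq p$.

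\begin{thm}\label{thm1}
Let $G$ be a connected semisimple group over $\Qb$, let $\rho_\bullet$ be a dense $G$-compatible system on $X$, and let $x$ be a closed point of $\overline X$. There is a $G$-valued Weil--Deligne representation $(r,N)$ over $\Qb$ such that, for every $\lambda\in\cL$, the pairs $\lambda(r,N)$ and $(r_\lambda^{\mathrm{ss}},N_\lambda)$ are conjugate under $G(\Qb_\ell)$.
\end{thm}

Wild ramification, nonzero $N$, and $p=2$ are all allowed, and no place $\lambda$ is excluded.

\begin{cor}\label{cor1}
In the situation of Theorem \ref{thm1}, the following hold.
\begin{enumerate}[(i)]
\item The centralizer of $\varphi_\lambda$ in $G$ is independent of $\lambda$ up to conjugacy. In particular, so is its component group.
\item Give $G$ its split $\Q$-structure. If the Frobenius classes of $\rho_\bullet$ are defined over a number field $E$, then the conjugacy class of $(r,N)$ is fixed by $\Gal(\Qb/E)$.
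\end{enumerate}
\end{cor}

\subsection{The structure of the paper}
Section \ref{sec2} contains two main theorems which do not mention local monodromy. Main theorem \ref{MI} concerns intersection numbers of curves on a surface, with coefficients in an orthogonal compatible system. It shows that certain determinants of such numbers come from the trace field, modulo squares. Main theorem \ref{MII} shows that this weak form of rationality forces independence of $\lambda$ for quantities that take only finitely many values.

In \S\ref{sec3} we construct surfaces whose intersection numbers contain a complete set of invariants of $\varphi_\lambda$. The puncture $x$ becomes a singular point of the surface, and \S\ref{puncture} computes its contribution in the presence of unipotent monodromy. This settles the case of an irreducible orthogonal system (Theorem \ref{orth}). A wreath product construction then gives Theorem \ref{thm1}.

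The last step in the proof of main theorem \ref{MI} uses that the discriminant of an even orthogonal monodromy group is defined over the trace field. This is a case of Hui's theorem on common forms of algebraic monodromy groups \cite[Thm.~1.1]{Hui}, which builds on Serre's Frobenius tori and on \cite{Ch04}. We prove the case we need by reading the discriminant from one Frobenius polynomial, much as is done for N\'eron--Severi lattices in \cite{Kl07}. The monodromy group itself is computed by the moment method of Larsen and Katz \cite{Ka05}. Results taken from the literature carry letters.

\section{Main theorems}\label{sec2}

\subsection{Statements}\label{statements}
Let $E\subset\Qb$ be a totally real number field. Let $S$ be a normal projective geometrically irreducible surface over a finite field of characteristic $p$. Let $j:S^\circ\to S$ be a smooth dense open subset, with reduced complement $D$. Suppose that for each $\lambda\in\cL$ we are given a lisse $E_\lambda$-sheaf $M=M_\lambda$ on $S^\circ$, with a nondegenerate symmetric form $\langle\ ,\ \rangle$, subject to the following conditions.
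\begin{enumerate}[(a)]
\item (Compatibility) The sheaves are pure of weight $0$, and their Frobenius polynomials have coefficients in $E$ independent of $\lambda$.
\item (Irreducibility) They are geometrically absolutely irreducible.
\item (Unipotence) Their local monodromy along every curve in $D$ is unipotent.
\end{enumerate}
Put $K=j_{!*}(M[2])[-2]$. Cohomology is always taken over $\bar k$. Poincar\'e duality gives a nondegenerate symmetric form on $H^2(S,K(1))$, written with a dot.

Let $Z\subset S$ be a geometrically irreducible curve meeting $S^\circ$. Denote by $T_Z$ the space of sections of $M$ over a smooth dense open subset of $Z_{\bar k}$. Its dimension is independent of $\lambda$ by (a). Each $t\in T_Z$ has a class $[Z,t]\in H^2(S,K(1))$, see Lemma \ref{cycles}. For a finite set $\cY$ of such curves, put $T_\cY=\bigoplus_{Z\in\cY}T_Z$. Given an ample line bundle $L$ and an integer $d$, define a symmetric form on $T_\cY$ by
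\begin{equation}\label{qd}
q_d(t,t')=[Z,t]\cdot[Z',t']-2d\,\delta_{Z,Z'}\,(L\cdot Z)\,\langle t,t'\rangle,\qquad t\in T_Z,\ t'\in T_{Z'}.
\end{equation}

\begin{mainthm}{I}\label{MI}
Let $\cZ$ be a finite set of curves as above such that Frobenius acts trivially on $T_\cZ$. For every sufficiently large $d$ there are an integer $R$ and elements $\delta_\lambda\in E_\lambda^\times$ with the following property. If $\cY\subset\cZ$ and $\dim T_\cY\equiv R\bmod2$, then there is $s_\cY\in E^\times$ such that
\[
\det(q_d|T_\cY)\in s_\cY\,\delta_\lambda\,E_\lambda^{\times2}\cup\{0\}\qquad\text{for all }\lambda\in\cL.
\]
\end{mainthm}

Call a function of four variables \emph{admissible} if it has the form
\begin{equation}\label{adm}
\Delta(\theta,r_0,r_1,r_2)=\bigl(r_1+A(r_0)\bigr)\bigl(r_2+B(r_0)\bigr)-\bigl(\theta+u(r_0)\bigr)^2,
\end{equation}
where $A,B,u$ are rational functions, $A$ is finite at $\infty$, and $B,u$ vanish at $\infty$. Let $\Lambda\subset E$ be the $\Z$-span of a $\Q$-basis, and put $\Omega_\ell=(\Lambda\otimes\Z_\ell)\times\Q_\ell^3$.

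\begin{mainthm}{II}\label{MII}
For each $\lambda\in\cL$, let $\Delta_\lambda$ be an admissible function over $\Qb$ whose image under $\lambda$ is defined over $E_\lambda$. Let $\cT\subset\Lambda\times\Q^3$. Assume the following.
\begin{enumerate}[(a)]
\item (Finiteness) Only finitely many functions occur among the $\Delta_\lambda$.
\item (Density) The set $\cT$ is dense in every finite product of spaces $\Omega_\ell$ with distinct $\ell\neq p$.
\item (Rationality modulo squares) For each $\tau\in\cT$ there is $s(\tau)\in E^\times$ such that $\Delta_\lambda(\tau)\in s(\tau)E_\lambda^{\times2}$ for all $\lambda$.
\end{enumerate}
Then $\Delta_\lambda$ is independent of $\lambda$.
\end{mainthm}

\subsection{Cycles with coefficients}
We use the theory of weights and the decomposition theorem from \cite{De80,BBD82}. The complex $K$ is pure of weight $0$. Its cohomology sheaves are $j_*M$ in degree $0$ and a finitely supported sheaf in degree $1$, and $H^i_y(S,K)=0$ for every point $y$ and $i\leq2$. Near a point where $S$ and the curve $D$ are smooth, $K=j_*M$.

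\begin{lemma}\label{cycles}\leavevmode
\begin{enumerate}[(i)]
\item For any irreducible curve $Z\subset S$, a class in $H^2_Z(S,K(1))$ is determined by its restriction to a neighbourhood of the generic point of $Z$. If $Z$ meets $S^\circ$, this identifies $H^2_Z(S,K(1))$ with $T_Z$. We write $[Z,t]$ for the class corresponding to $t$.
\item A transversal intersection point of $Z$ and $Z'$ in $S^\circ$ contributes $\langle t,t'\rangle$ to $[Z,t]\cdot[Z',t']$. Suppose that $Z$ is smooth, lies in the smooth locus of $S$, and meets $D$ transversally at smooth points. Then $[Z,t]=t\cup\cl(Z)$ and $[Z,t]\cdot[Z,t']=Z^2\langle t,t'\rangle$.
\item Let $\pi:S'\to S$ be a birational morphism of normal projective surfaces with exceptional curve $\Xi$, and let $K'$ be the complex attached to $M$ on $S'$. The natural map
\[
C_\Xi:H^2_\Xi(S',K'(1))\to H^2(\Xi,K'(1))
\]
is an isomorphism between dual spaces, pure of weight $0$. If $\beta(t)$ denotes the restriction to $\Xi$ of the class of $t$ on the strict transform of $Z$, then
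\begin{equation}\label{schur}
([Z,t]\cdot[Z',t'])_S=([Z,t]\cdot[Z',t'])_{S'}-\langle C_\Xi^{-1}\beta(t),\beta(t')\rangle.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first assertion follows from $H^2_y(S,K)=0$. The space $H^2_Z(S,K(1))$ is dual to $H^2(Z,K(1))$. For a small dense open $Z^\circ\subset Z$, there is an exact sequence
\begin{equation}\label{top}
H^0(Z,\underline H^1K(1))\to H^2_c(Z^\circ,K(1))\to H^2(Z,K(1))\to0,
\end{equation}
whose first term has negative weights. If $Z$ meets $S^\circ$, the middle term is dual to $T_Z$ and pure of weight $0$, so the first map vanishes.

(ii) Both assertions follow once $[Z,t]=t\cup\cl(Z)$ is known near the points concerned. By Abhyankar's lemma, $t$ extends to a section of $K|_Z$ at the points of $Z\cap D$. So the cup product is defined, and it equals $[Z,t]$ by (i).

(iii) The complex $R\pi_*K'[2]$ is self-dual and has stalks in degrees $\leq0$, hence is perverse. It is pure, so it is the direct sum of $K[2]$ and a finitely supported sheaf. The decomposition is unique and orthogonal. The second summand has stalk $H^2(\Xi,K')$ and costalk $H^2_\Xi(S',K')$, which proves the first assertion. By (i), the class $[Z,t]$ on $S$ differs from the class on $S'$ by an element of $H^2_\Xi(S',K'(1))$. It is orthogonal to this space, and \eqref{schur} follows.
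\end{proof}

\subsection{Proof of main theorem \ref{MI}}
We shall use the following form of Larsen's eighth moment conjecture.

\begin{quoted}{C}[Guralnick--Tiep {\cite[Thm.~1.4]{GT05}}]\label{GT}
Let $n\geq5$, and let $\Gamma\subset\OO_n(\C)$ be a Zariski closed subgroup with reductive identity component. If the space of $\Gamma$-invariants in $(\C^n)^{\otimes8}$ has the same dimension as for $\OO_n$, namely $105$, then $\Gamma\supset\SO_n$.
\end{quoted}

\subsubsection{A family of double covers}
Choose a nonempty finite set $\Sigma\subset S$ containing the singular points of $S$, the isolated points of $D$, and the singular points of $D\cup\bigcup\cZ$. Let $\cA$ be the affine space $H^0(S,L^d)\oplus H^0(S,L^{2d})$. A point $s=(a,b)$ defines a double cover
\[
\pi_s:S_s\to S,\qquad v^2+av+b=0,
\]
inside the total space of $L^d$, with involution $v\mapsto-a-v$. Let $\cA^\circ$ be the open set where $\pi_s$ is \'etale over $\Sigma$ and the preimages of $S\setminus\Sigma$ and $D\setminus\Sigma$ are smooth.

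For $s\in\cA^\circ$, the complex attached to $\pi_s^*M$ on $S_s$ is $\pi_s^*K$. These complexes form a locally acyclic family over $\cA^\circ$. Indeed, near $\Sigma$ the family is \'etale locally constant, and elsewhere it is the direct image of a tame sheaf along a relative smooth divisor \cite[XIII, 2.1.11]{SGA7}. So the anti-invariant parts of $H^2(S_s,\pi_s^*K(1))$ form a lisse sheaf $\cH$ on $\cA^\circ$. It is pure of weight $0$ and has a nondegenerate symmetric form. Since $\cA^\circ$ is connected, the determinant of this form modulo squares is the same on all fibres. Let $\delta_\lambda$ represent it, and let $R$ be the rank of $\cH$.

The anti-invariant part of $\pi_{s*}\pi_s^*K$ vanishes on the branch locus $a^2=4b$, whose complement is affine. By Artin vanishing and duality, its cohomology is concentrated in degree $2$. By Gabber's theorem \cite[Thm.~3]{Fu02}, the Frobenius traces on the stalks of $K$ lie in $E$ and are independent of $\lambda$. Hence $R$ is independent of $\lambda$, and the Frobenius polynomials of $\cH$ have coefficients in $E$ independent of $\lambda$.

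\subsubsection{Covers in which $\cY$ splits}
Put $Y=\bigcup\cY$, and let $\cA_\cY\subset\cA$ be the subspace where $b$ vanishes on $Y$. Let $\cA_\cY^\circ\subset\cA_\cY\cap\cA^\circ$ be the open set where $a|_Y$ has simple zeros.

This set is nonempty for large $d$. Over $Y$, the cover is \'etale where $a\neq0$, and it is smooth over a zero of $a|_Y$ provided $db\neq0$ there. A general pair satisfies this and is \'etale over $\Sigma$. Away from $Y\cup\Sigma$, the first jets of $a$ and $b$ can be prescribed. So being singular at a given point of the total space is a condition of codimension $4$ on a space of dimension $3$. Over $D$ the two numbers are $3$ and $2$.

For $s\in\cA_\cY^\circ$, the preimage of $Z\in\cY$ is the union of $Z^+=\{v=0\}$ and $Z^-=\{v=-a\}$. These meet transversally in $d(L\cdot Z)$ points above $S^\circ$, and $Z^+$ does not meet $Z'^-$ for $Z'\neq Z$. We have $\pi_s^*[Z,t]=[Z^+,t]+[Z^-,t]$, and $\pi_s^*$ doubles intersection numbers. Therefore the map
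\begin{equation}\label{antiinv}
T_\cY\to\cH_s,\qquad t\mapsto[Z^+,t]-[Z^-,t],
\end{equation}
pulls the intersection form back to $2q_d$. Its transpose is given by restriction to the curves $Z^\pm\cong Z$, so it is a morphism of sheaves on $\cA_\cY^\circ$. At each $\lambda$ where $q_d|T_\cY$ is nondegenerate, we obtain an orthogonal decomposition
\begin{equation}\label{orthdec}
\cH|_{\cA_\cY^\circ}=T_\cY\perp\cH'.
\end{equation}
If there is no such $\lambda$, there is nothing to prove. Fix one.

\subsubsection{The monodromy of $\cH'$}
Let $\F$ be a finite extension of the base field. For $y\in S(\F)$, let $f(y)$ be the trace of Frobenius on $K_y$, a real number. Put $\xi_s(y)=\#\pi_s^{-1}(y)(\F)-1$. On $Y$ we have $\xi_s=1$ outside a bounded number of points, and $\sum_{y\in Y(\F)}f(y)=|\F|\dim T_\cY+O(|\F|^{1/2})$. So the trace of Frobenius on $\cH'_s$ is
\begin{equation}\label{trace}
|\F|^{-1}\sum_{y\in(S\setminus Y)(\F)}f(y)\xi_s(y)+O(|\F|^{-1/2}).
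\end{equation}
The numbers $f(y)$ are $O(1)$ outside $\Sigma$ and $O(|\F|^{1/2})$ on $\Sigma$. By irreducibility, $\sum f(y)^2\sim|\F|^2$.

Fix $m$ and take $d$ large. For $s$ uniformly distributed in $\cA_\cY(\F)$, the values of $s$ at any $2m$ distinct points outside $Y$ are independent and uniformly distributed. Each $\xi_s(y)$ has mean $0$ and variance $1+o(1)$, and is bounded by $1$. When a power of the sum in \eqref{trace} is expanded, only the terms in which every $y$ occurs exactly twice contribute in the limit $|\F|\to\infty$. Thus its moments of order $\leq2m$ tend to those of a standard Gaussian. The complement of $\cA_\cY^\circ$ has density tending to $0$. By Cauchy--Schwarz, the moments of order $\leq m$ of the trace function of $\cH'$ have the same limits.

These traces are bounded by the rank of $\cH'$, so the rank exceeds $8$ if $m$ was chosen large. By purity and the trace formula, the eighth moment shows that the geometric invariants in $\cH'^{\otimes8}$ have dimension $105$. By Theorem \ref{GT}, the geometric monodromy group of $\cH'$ contains the special orthogonal group.

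\subsubsection{Conclusion}
Suppose $\dim T_\cY\equiv R\bmod2$. Then $\cH'$ has even rank. By Chebotarev's theorem there is a closed point $s\in\cA_\cY^\circ$ whose Frobenius $\Phi$ has no eigenvalue $\pm1$ on $\cH'_s$. The characteristic polynomial of $\Phi$ on $\cH'_s$ has coefficients in $E$, and it is the same at every $\lambda$ where \eqref{orthdec} holds.

The operator $\Phi-\Phi^{-1}$ is invertible and skew-adjoint. So $(z,z')\mapsto z\cdot(\Phi-\Phi^{-1})z'$ is a nondegenerate alternating form, and its determinant is a square. Hence the determinant of the form on $\cH'_s$ is $\det(\Phi-\Phi^{-1})$ modulo squares. By \eqref{orthdec}, the theorem holds with $s_\cY=2^{\dim T_\cY}\det(\Phi-\Phi^{-1})$.\qed

\subsection{Proof of main theorem \ref{MII}}

\begin{lemma}\label{localsq}
Let $\Delta\neq\Delta'$ be admissible functions over $E_\lambda$. Then $\Delta/\Delta'$ is a nonzero square in $E_\lambda$ on one nonempty open subset of $\Omega_\ell$, and a nonsquare on another.
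\end{lemma}

\begin{proof}
Over the field $E_\lambda(r_0)$, the polynomials $-\Delta$ and $-\Delta'$ are irreducible and monic in $\theta$. So their resultant in $\theta$ is a nonzero function of $(r_0,r_1,r_2)$. Choose a nonzero integer $\theta_0\in\Lambda$. Take $r_1\in\Q_\ell$ large, $r_2$ close to $\theta_0^2/r_1$, and then $r_0$ very large, in such a way that the resultant does not vanish. As a polynomial in $\theta$, the function $\Delta$ is now close to $\theta_0^2-\theta^2$. So it has a simple root in $E_\lambda$ near $\theta_0$, and this is not a root of $\Delta'$. The root lies in the image of $\Lambda\otimes\Z_\ell$, which is open in $E_\lambda$. Near it, $\Delta/\Delta'$ takes every square class.
\end{proof}

Let $E'$ be a Galois number field containing $E$ and the coefficients of all $\Delta_\lambda$. Choose one $\lambda$ above each prime $\ell\ne p$ that splits completely in $E'$. By (a), one function $\Delta$ occurs for a set of these primes of positive upper Dirichlet density. By (c), the numbers $s(\tau)\Delta(\tau)$ are squares at all the corresponding places of $E'$. By Chebotarev's theorem, they lie in a finite subgroup of $E'^\times/E'^{\times2}$. Hence there is a Galois number field $E''\supset E'$ in which they are all squares.

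For $\sigma\in\Gal(E''/E)$, the ratio $\Delta(\tau)/(\sigma\Delta)(\tau)$ is then a square in $E''$ for every $\tau\in\cT$. Apply (b) and Lemma \ref{localsq} at a prime that splits completely in $E''$. We get $\sigma\Delta=\Delta$, so $\Delta$ is defined over $E$. The classes $g(\tau)$ of $s(\tau)\Delta(\tau)$ lie in the finite group
\[
\mathcal G=\ker(E^\times/E^{\times2}\to E''^\times/E''^{\times2}),
\]
and $\Delta_\lambda(\tau)/\Delta(\tau)\in g(\tau)E_\lambda^{\times2}$ for every $\lambda$.

Suppose that $\Delta_\lambda\neq\Delta$ for $m$ embeddings $\lambda$ above distinct primes. By (b) and Lemma \ref{localsq}, the function $g$ takes at least $2^m$ values, so $2^m\leq|\mathcal G|$. Therefore $\Delta_\lambda=\Delta$ above all but finitely many primes. Each $g(\tau)$ is then a square at almost all places of $E$, hence is trivial. A last application of Lemma \ref{localsq} gives $\Delta_\lambda=\Delta$ for every $\lambda$.\qed

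\section{Independence of $\ell$ of local monodromy}\label{sec3}

\subsection{Finiteness and Bertini theorems}

\begin{lemma}\label{finite}
The parameters $\varphi_\lambda$ of a dense $H$-compatible system at a given point lie in finitely many $H$-conjugacy classes, each of which contains a parameter over $\Qb$.
\end{lemma}

\begin{proof}
Embed $H$ in $\GL(V)$. By Theorem \ref{Del}, all $\varphi_\lambda$ are conjugate in $\GL(V)$ to one parameter over $\Qb$. The Zariski closure $\Gamma$ of its image has reductive identity component. The homomorphisms $\Gamma\to H$ that are conjugate in $\GL(V)$ to the inclusion form a variety over $\Qb$. Every $H$-orbit in it is open, because $H^1(\Gamma,\operatorname{Lie}H)=0$.
\end{proof}

Let $F\in W$ be a geometric Frobenius, and let $F_u$ be the unipotent part of $r_\lambda(F)$. It commutes with $r_\lambda^{\mathrm{ss}}(W)$ and with $N_\lambda$. By Theorem \ref{Del}(ii), the diagonal factor in \eqref{param} is the hyperbolic part of $r_\lambda^{\mathrm{ss}}(F)$, so $F_u$ commutes with it too. An $\mathfrak{sl}_2$-triple is determined by two of its members, so $F_u$ lies in the centralizer of $\varphi_\lambda$. This centralizer is reductive. We record the consequence:
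\begin{equation}\label{contract}
\text{$F_u$ can be conjugated arbitrarily close to $1$ without changing $\varphi_\lambda$.}
\end{equation}

We shall also use the following remark. If the pullback of a dense compatible system to a smooth variety is geometrically dense for one $\lambda$, then it is so for all $\lambda$. Indeed, its geometric monodromy groups are reductive by purity, and the dimensions of their invariants in any representation are determined by Frobenius traces.

\begin{lemma}\label{bertini}
Let $Y$ be a smooth irreducible projective variety of dimension $\geq2$ over $\bar k$, with a lisse sheaf on a dense open subset. Let $Y'\subset Y$ be a finite curvilinear subscheme (resp.\ a nodal curve). Then $Y'$ lies on a smooth irreducible projective curve (resp.\ surface) in $Y$ which meets the open subset and on which the sheaf has the same monodromy group.
\end{lemma}

\begin{proof}
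Cut repeatedly by general hypersurfaces of large degree containing $Y'$. The sections are smooth by \cite[Thm.~7]{AK79}. The linear system embeds $Y\setminus Y'$, so a given connected \'etale cover of the open subset remains connected on a general section \cite[Thm.~6.3]{Jo83}. One cover suffices, since the Frattini subgroup of a compact $\ell$-adic Lie group is open.
\end{proof}

\subsection{Orthogonal systems}
Call an automorphism of $H_\C$ \emph{class-preserving} if it fixes every semisimple conjugacy class. The following theorem is proved in \S\ref{covering}--\S\ref{prooforth}.

\begin{thm}\label{orth}
Let $H\subset\OO(V)$ be an irreducible subgroup with trivial centre and semisimple identity component. Let $\rho_\bullet$ be a dense $H$-compatible system on a curve $C$ over $k$, with parameters $\varphi_\lambda$ at a point $c\in\overline C(k)\setminus C(k)$. For all $\lambda,\lambda'\in\cL$ there is a class-preserving automorphism $\alpha$ with $\varphi_{\lambda'}=\alpha\circ\varphi_\lambda$.
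\end{thm}

Let $\cV=\cV_\lambda$ be the sheaf attached to $V$, and $E$ its trace field. Since $\cV$ is self-dual and pure of weight $0$, the field $E$ is totally real.

\subsubsection{A covering of $C$}\label{covering}

\begin{lemma}\label{cover}
There are a finite covering $\overline{C'}\to\overline C$ of smooth projective geometrically connected curves over $k$, Galois over $\bar k$, and a point $c'\in\overline{C'}(k)$ above $c$, with the following properties. Here $C'$ is the preimage of $C$.
\begin{enumerate}[(i)]
\item The sheaves $\cV$ have unipotent local monodromy on $C'$.
\item Every lisse sheaf on $C$ has the same geometric monodromy group on $C'$.
\item There is an integer $n_0$ with the following property. If an endomorphism of $C'_{\bar k}$ lifts the $n$th power of the Frobenius of $C$, with $n\geq n_0$, then the traces on $\cV$ of the $q^n$-Frobenius at the images of its fixed points span $E$ over $\Q$.
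\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{Del}, there is a finite separable extension of each boundary local field that makes all $\cV_\lambda$ unipotent. By weak approximation, choose a separable extension of $k(C)$ of large prime degree that has these extensions among its completions. We also require it to be totally ramified at one point of $C$ and to have a transposition as inertia at another. Its geometric Galois group is then the full symmetric group. The Galois closure satisfies (i). It satisfies (ii) because the symmetric group is normally generated by the inertia at a point of $C$. A twist by an element of the Galois group makes a chosen point $c'$ rational.

For (iii), consider the members $\cV^\sigma$ of the system, for a fixed $\ell$, whose trace functions are the conjugates of that of $\cV$ under the embeddings $\sigma$ of $E$. If two of them were geometrically isomorphic, they would differ by a character of $\Gal(\bar k/k)$. This character would be trivial, because the arithmetic and geometric monodromy groups coincide and contain no scalar other than $1$. So they are pairwise geometrically nonisomorphic on $C$, and by (ii) also on $C'$. An endomorphism as in (iii) is the Frobenius of a form of $C'$ over $\F_{q^n}$. By \cite{De80}, the Gram matrix of the trace functions of the $\cV^\sigma$ on its fixed points is $q^n(1+O(q^{-n/2}))$, uniformly in the form. For large $n$ these functions are linearly independent, which proves (iii).
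\end{proof}

Let $F$ be the Frobenius endomorphism of $\overline{C'}_{\bar k}$, and $I'$ the stabilizer of $c'$ in the Galois group. For $w\in I'$ and for $w$ a power of $F$, there is a canonical isometry $\varepsilon_w:w^*\cV\to\cV$. On the punctured strict henselization at $c'$, the monodromy filtration of $\cV$ has constant graded pieces. We identify $\Gr\cV$ with $V$ by means of the grading defined by $\varphi_\lambda|_{\SL_2}$. Then $\varepsilon_w$ acts on $\Gr\cV$ as $r_\lambda(w)$. Here $I'$ is regarded as a quotient of $I$, and $F$ as a geometric Frobenius in $W$.

\subsubsection{Moments}\label{moments}
Let $H_c$ be a maximal compact subgroup of $H(\C)$. Fix points $\eta_1,\dots,\eta_m\in C'(\bar k)$, of degrees $d_1,\dots,d_m$. Let $\gamma_i\in H_c$ be conjugate to the semisimple part of the Frobenius at $\eta_i$.

Let $J$ be a nonempty finite set with a permutation $j\mapsto j^+$. For each $j\in J$ choose an element $w_j\in I'\cup\{F\}$, an index $i(j)\in\{1,\dots,m\}$, and an integer $n_j$. For $h\in\SL_2(\C)$ and $g\in H_c^m$, put
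\[
x_j=\omega_j\,g_{i(j)}\gamma_{i(j)}^{n_j}g_{i(j)}^{-1},\qquad
\omega_j=\begin{cases}\varphi_\lambda(w_j,1)&\text{if }w_j\in I',\\ \varphi_\lambda(F,h)&\text{if }w_j=F.\end{cases}
\]
Define
\begin{equation}\label{mu}
\mu_\lambda(h)=\int_{H_c^m}\ \prod_{\text{cycles }(j,j^+,\dots)}\tr_V(x_jx_{j^+}\cdots)\,dg,
\end{equation}
where $dg$ is the Haar probability measure.

\begin{prop}\label{momentprop}
If $n_j\geq n_0$ for all $j$, then $\mu_\lambda(h)$ is independent of $\lambda$.
\end{prop}

The proof occupies \S\ref{surfaces}--\S\ref{proofmoment}. We may assume that $j\mapsto i(j)$ is surjective.

\subsection{A family of surfaces}\label{surfaces}

\subsubsection{Three subvarieties}
Fix an integer $n\geq1$. Put $\tilde w_j=w_j$ if $w_j\in I'$ and $\tilde w_j=F^n$ if $w_j=F$. Let $Y$ be the product of $2|J|$ copies of $C'_{\bar k}$, with coordinates $(y_j,y_j')_{j\in J}$. Let $M$ be the exterior product of copies of $\cV$. Consider the subvarieties
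\begin{align*}
Y_0&:\quad y'_j=y_{j^+}\text{ for all }j,\quad y'_j=y'_{j'}\text{ whenever }i(j)=i(j');\\
Y_1&:\quad y'_j=\tilde w_j(y_j)\text{ for all }j;\\
Y_2&:\quad y_{j^+}=F^{n_jd_{i(j)}}(y'_j)\text{ for all }j.
\end{align*}
Each is a power of $C'_{\bar k}$. By Lemma \ref{cover}(ii), the sections of $M$ on $Y_0$ form the space
\[
T_0=\sM^{H^m},\qquad\text{where }\sM=V^{\otimes2|J|}.
\]
Here the $i$th copy of $H$ acts on the factors $y'_j,y_{j^+}$ with $i(j)=i$. Let $\av:\sM\to T_0$ be the averaging projection. The sections of $M$ on $Y_1$ (resp.\ $Y_2$) form a line. It is spanned by the tensor product $t_1$ (resp.\ $t_2$) of the isometries $\varepsilon_w$ attached to the defining equations. We have $\langle t_1,t_1\rangle=\langle t_2,t_2\rangle=(\dim V)^{|J|}$.

For $\sigma\in\Gal(\Qb_\ell/E_\lambda)$, the sheaves $\sigma\cV$ and $\cV$ on $C$ are irreducible with the same traces. So there is an isometry between them, unique up to sign. The sign cancels on $M$, which has an even number of factors. Hence $M$ descends to an $E_\lambda$-sheaf, and its form, $t_1$ and $t_2$ are defined over $E_\lambda$. We use this model from now on.

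We need three kinds of intersection points.
\begin{itemize}
\item The closures of $Y_0$ and $Y_1$ meet at the boundary point $P=(c',\dots,c')$.
\item $Y_0$ and $Y_2$ meet at the point $P'$ with $y'_j=y_{j^+}=\eta_{i(j)}$.
\item A point of $Y_1\cap Y_2$ is the choice, for each cycle in $J$, of a fixed point of an endomorphism as in Lemma \ref{cover}(iii). The value of $\langle t_1,t_2\rangle$ there is the product of the corresponding Frobenius traces.
\end{itemize}
The values in the last item lie in $E$, are independent of $\lambda$, and span $E$. Choose a $\Q$-basis of $E$ among them. Let $\Lambda$ be its $\Z$-span and $\Lambda^+$ its $\Z_{\geq0}$-span.

\subsubsection{Curves}
Fix $\theta\in\Lambda^+$, and choose a list of points of $Y_1\cap Y_2$, with repetitions, at which the values of $\langle t_1,t_2\rangle$ add up to $\theta$. Apply Lemma \ref{bertini} to $\overline{Y_i}\times\PP^1$. We get smooth projective curves $Z_i\to\overline{Y_i}$, for $i=0,1,2$, on which $M$ has the same sections as on $Y_i$. They carry distinct marked points above the relevant points among $P$, $P'$ and the members of the list. We also prescribe tangent vectors above $P$. In terms of a $k$-rational parameter $z$ at $c'$, all coordinates have derivative $1$ along $Z_0$, and all $y_j$ have derivative $1$ along $Z_1$.

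Glue $Z_0$ to $Z_1$ above $P$, glue $Z_0$ to $Z_2$ above $P'$, and glue $Z_1$ to $Z_2$ above each member of the list. Add a disjoint copy $Z_3$ of $Z_2$. The result is a nodal curve mapping to $\overline Y$.

\subsubsection{Surfaces}
Along $Z_1$, the derivative of a coordinate at $P$ is an element $\zeta\in\bar k$. It is $0$ exactly for the coordinates $y'_j$ with $w_j=F$. Let $J_\zeta$ be the set of coordinates with derivative $\zeta$. Blow up the point $(c',\dots,c')$ in each factor $\overline{C'}{}^{J_\zeta}$ of $\overline Y$, and call the product of the results $\widetilde Y$. The ratio of two coordinates in the same set $J_\zeta$ tends to $1$ at $P$, along $Z_0$ and along $Z_1$. So the nodal curve maps to $\widetilde Y$. Embed it in the product of $\widetilde Y$ and a projective space. By Lemma \ref{bertini} it lies on a smooth projective surface $S$ on which $M$ is irreducible.

We again write $P$ for the point $Z_0\cap Z_1$ of $S$. Near $P$, the coordinates in $J_\zeta$ have a common divisor $L_\zeta$. Their differential takes the values $1$ and $\zeta$ on the tangent vectors of $Z_0$ and $Z_1$. Thus the boundary near $P$ consists of smooth, pairwise transversal branches $L_\zeta$. The curves $Z_0$ and $Z_1$ are transversal to these and to each other, with one exception: if $J_0\neq\emptyset$, then $Z_1$ has contact of order $q^n$ with $L_0$.

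On the strict henselization at $P$, the sheaf $M$ is filtered with constant graded sheaf $\Gr M=\sM$. The logarithm of its monodromy around $L_\zeta$ is the sum $N_\zeta$ of the operators $N_\lambda$ on the factors in $J_\zeta$. A section of $M$ along $Z_0$ or $Z_1$ lies in weights $\leq0$. We use the same letter for its image in $\Gr_0M\subset\sM$.

Blow up boundary points other than $P$ until the curves $Z_i$ meet the boundary transversally at smooth points away from $P$. Now fix an integer $e\geq0$. Blow up $P$, with exceptional curve $Q$, and then blow up $e$ general points of $Q$. Call the resulting surface $S_e$. The strict transform of $Q$ is a smooth rational curve with self-intersection $-1-e$. Contract it \cite{Ar62} to obtain a normal projective surface $\overline S_e$. The curves $Z_0$ and $Z_1$ pass through the image of $Q$.

\subsection{The contribution of the puncture}\label{puncture}
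The group $\SL_2^{2|J|}$ acts on $\sM$ through $\varphi_\lambda$. Let $U\subset\sM$ be the space of invariants of the diagonal $\SL_2$. It contains $T_0$. For $h\in\SL_2$, let $h_0$ be the operator acting by $h$ on the factors in $J_0$ and trivially on the others. Then $U=\bigoplus_aU_a$, where $U_a$ lies in the $\Sym^a$-isotypic part for this action. Explicitly, $U_a$ is the tensor product of the line $(\Sym^a\otimes\Sym^a)^{\SL_2}$ with a multiplicity space. Let $\pr_a:U\to U_a$ be the projection.

The image of $t_1$ in $\sM$ is $\bigotimes_jr_\lambda(\tilde w_j)$. Let $t_1^\flat$ be the tensor obtained on replacing $r_\lambda(F)$ by $\varphi_\lambda(F,1)F_u$. It lies in $U$, and \eqref{param} gives
\begin{equation}\label{flat}
t_1=\operatorname{diag}(q^{n/2},q^{-n/2})_0\;t_1^\flat.
\end{equation}

\begin{prop}\label{local}
For $i,i'\in\{0,1\}$ there are elements $\kappa_{ii'}$ of the group algebra $\Q[\SL_2(\Q)^{2|J|}]$, depending only on $(w_j)$, $n$ and $e$, with the following properties.
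\begin{enumerate}[(i)]
\item On $\overline S_e$ we have
\[
[Z_i,t]\cdot[Z_{i'},t']=\delta_{ii'}\,b_i\langle t,t'\rangle+\langle t,\kappa_{ii'}t'\rangle,
\]
where the integers $b_i$ depend on the surface but not on $\lambda$.
\item For $t\in T_0$, the number $\langle t,\kappa_{01}t_1\rangle$ is a rational function of $e$, with expansion at infinity
\[
\frac1e\sum_aq^{-an/2}\langle t,\pr_at_1^\flat\rangle+O(e^{-2}).
\]
\end{enumerate}
\end{prop}

\begin{proof}
(i) If $J_0\neq\emptyset$, keep blowing up the point $Z_1\cap L_0$ of $S_e$ until the two curves are separated. Let $\Xi$ be the curve on the resulting surface that is contracted in $\overline S_e$. Lemma \ref{cycles}(ii) now applies to $Z_0$ and $Z_1$, and we take $b_i=Z_i^2$. By \eqref{schur}, it remains to examine the form $-\langle C_\Xi^{-1}\beta(t),\beta(t')\rangle$.

Here $\beta(t)$ is the restriction of $t\cup\cl(Z_i)$ to $\Xi$. It depends only on the value of $t$ in the stalk of $j_*M$ at $Z_i\cap\Xi$. This stalk has weights $\leq0$ and $H^2(\Xi,K(1))$ is pure of weight $0$. So $\beta(t)$ depends only on the image of $t$ in $\Gr_0M$.

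The maps $C_\Xi$ and $\beta$, and the duality pairing, depend only on the restriction of $M$ to the strict henselization at $P$, and they are additive in it. Decompose $\sM$ under one copy of $\SL_2$ for each set $J_\zeta$. This expresses the restriction as a direct sum of sheaves
\[
M_{\mathbf a}=\bigotimes_\zeta\Sym^{a_\zeta}\mathcal K_\zeta,
\]
where $\mathcal K_\zeta$ is the rank two unipotent Kummer sheaf of an equation of $L_\zeta$. It suffices to show that, for each $M_{\mathbf a}$, the form is given on $\Gr_0M_{\mathbf a}$ by a rational matrix depending only on $\mathbf a$, $(w_j)$, $n$ and $e$. Indeed, the group algebra maps onto the product of the endomorphism algebras of finitely many distinct irreducible representations.

To see this, lift the configuration to the Witt vectors of $\bar k$. If $J_0\neq\emptyset$, first choose \'etale coordinates $(z',z'')$ at $P$ in which $L_0$ is $z'=0$ and $Z_1$ is $z'=z''^{q^n}$, and keep these equations. Lift the other branches so that they pass through the origin, and lift the centres of the blow-ups. We obtain a relative normal crossings divisor, and the sheaves $M_{\mathbf a}$ lift. By \cite[XIII, 2.1.11]{SGA7}, the intermediate extension, and its $*$- and $!$-restrictions to the strata, commute with base change and are tame and lisse along the strata. Since $\Xi$ is proper, the spaces and maps under consideration are the same on the special fibre and on a complex fibre.

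On the complex fibre they come from a $\Q$-local system on the complement of a plane curve germ. The topological type of the germ and of its blow-ups depends only on $(w_j)$, $n$ and $e$. The comparison involves a choice of generator of $\Z_\ell(1)$, but this does not affect $\Gr_0$. This proves (i).

(ii) We apply \eqref{schur} to $S_e\to\overline S_e$. The generic stalk of $K$ along $Q$ is the kernel of $N=\sum_\zeta N_\zeta$. It has weights $\leq0$, and its weight $0$ quotient is the constant sheaf $U$. By \eqref{top} and purity, $H^2(Q,K(1))=U$. By duality $H^2_Q(S_e,K(1))=U$ as well. Write $C_e:U\to U$ for the map $C_Q$. Since $Z_0$ and $Z_1$ are disjoint on $S_e$,
\begin{equation}\label{kappa}
\langle t,\kappa_{01}t_1\rangle=-\langle C_e^{-1}\beta(t),\beta(t_1)\rangle.
\end{equation}
We compute the three terms.

First, $Z_0$ meets $Q$ transversally at a smooth point of the boundary. So $\beta(t)=t$.

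Next, near a general point of $Q$, the sheaf $M$ is the direct sum of the constant sheaf $U$ and its orthogonal complement. By Lemma \ref{cycles}(i), the class corresponding to $t'\in U$ equals $t'\cup\cl(Q)$ there. When the point is blown up, this class pulls back to the corresponding class on the strict transform of $Q$, plus $t'$ times the class of the new exceptional curve. Restricting to $Q$ gives $C_et'=C_{e+1}t'+t'$. Thus $C_e=C_0-e$.

Finally, we claim that
\begin{equation}\label{congr}
\beta(t_1)\equiv t_1\pmod{N_0\sM}.
\end{equation}
Work on the strict henselization at the point $y=Z_1\cap Q$. The quotient $M''=M/N_0M$ is unramified along $L_0$, so the complex attached to it is $K''=j_*M''$. The curve $Z_1$ is transversal to $Q$. Hence the map $K\to K''$ sends $[Z_1,t_1]$ to $t_1''\cup\cl(Z_1)$, where $t_1''$ is the image of $t_1$. Indeed, the two classes agree generically and $H^2_y(K'')=0$. The restriction of this class to $Q$ is
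\[
t_1''\in H^2_y(Q,K''(1))=\ker(N|M'').
\]
On the other hand, $H^2_y(Q,K(1))$ is a quotient of $\ker N$. Its maps to $\ker(N|M'')$ and to $H^2(Q,K(1))=U$ are induced by the natural projections. So some element of $\ker N$ maps to $t_1''$ and to $\beta(t_1)$. Taking weight $0$ parts gives \eqref{congr}.

The space $U$ injects into $\sM/N_0\sM$, because the invariant vector of $\Sym^a\otimes\Sym^a$ has a nonzero component along the lowest weight vector of the second factor. The operator in \eqref{flat} acts on the image of $U_a$ by $q^{-an/2}$. So \eqref{congr} gives $\beta(t_1)=\sum_aq^{-an/2}\pr_at_1^\flat$. Substituting in \eqref{kappa} proves (ii).
\end{proof}

\subsection{Proof of Proposition \ref{momentprop}}\label{proofmoment}

\subsubsection{The intersection form}
Fix $n$ and $e$. At a general point of $Z_i$, choose coordinates $(z',z'')$ in which $Z_i$ is $z''=0$. Blowing up the ideal $(z',z''^{\,l})$ gives a normal surface and lowers the self-intersection of $Z_i$ by $1/l$. The sheaf $M$ is constant near the point, so $[Z_i,t]\cdot[Z_i,t']$ drops by $\langle t,t'\rangle/l$, and no other intersection number changes. By repeating this we can lower the self-intersections of $Z_0,Z_1,Z_2$ by arbitrary positive rational numbers.

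The resulting surface and curves are defined over a finite field, over which Frobenius acts trivially on the spaces $T_{Z_i}$. The conditions of \S\ref{statements} hold. Choose an ample $L$ and a large $d$. By Lemma \ref{cycles} and Proposition \ref{local}, the form \eqref{qd} is given, for $t,t'\in T_0$, by
\begin{align*}
q_d(t,t')&=r_0\langle t,t'\rangle+\langle t,\kappa_{00}t'\rangle,&
q_d(t,t_1)&=\langle t,\kappa_{01}t_1\rangle,&
q_d(t,t_2)&=\langle t,t_2\rangle,\\
q_d(t_1,t_1)&=r_1+\langle t_1,\kappa_{11}t_1\rangle,&
q_d(t_2,t_2)&=r_2,&
q_d(t_1,t_2)&=\theta.
\end{align*}
Here $t_2$ is evaluated at $P'$, and $r_0,r_1,r_2$ are rational numbers independent of $\lambda$. The line $T_{Z_3}$ is orthogonal to the rest, and $q_d$ is nonzero on it for large $d$.

Put $v_1=\av(\kappa_{01}t_1)$ and $v_2=\av(t_2)$, and let $\Psi$ be the inverse of $r_0+\av\circ\,\kappa_{00}$ on $T_0$. Then
\[
\Delta_\lambda:=\frac{\det(q_d|T_0\oplus E_\lambda t_1\oplus E_\lambda t_2)}{\det(q_d|T_0)}
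\]
is the admissible function \eqref{adm} with
\begin{equation}\label{ABu}
A=\langle t_1,\kappa_{11}t_1\rangle-\langle v_1,\Psi v_1\rangle,\qquad B=-\langle v_2,\Psi v_2\rangle,\qquad u=-\langle v_1,\Psi v_2\rangle.
\end{equation}
These functions are defined over $E_\lambda$, since $q_d$ is. They do not depend on the surface.

\subsubsection{The conditions of main theorem \ref{MII}}
The functions \eqref{ABu} are unchanged when $(r_\lambda,\varphi_\lambda)$ is conjugated in $H$, and when the Frobenius at one $\eta_i$ is conjugated in $H$. By continuity and \eqref{contract}, we may replace $F_u$ by $1$ and the Frobenius at $\eta_i$ by $\gamma_i$. So $\Delta_\lambda$ depends only on the conjugacy class of $\varphi_\lambda$. By Lemma \ref{finite}, it is defined over $\Qb$ and condition (a) holds. The same applies to the characteristic polynomial of $\av\circ\,\kappa_{00}$.

Let $\cT$ be the set of tuples $(\theta,r_0,r_1,r_2)$ arising from the construction, with $d$ large enough for main theorem \ref{MI}. We discard those for which one of the two determinants vanishes at some $\lambda$; they lie on finitely many hypersurfaces. For any finite set of primes, $\Lambda^+$ is dense in $\prod\Lambda\otimes\Z_\ell$ and the positive rationals are dense in $\prod\Q_\ell$. Once the surface and $L$ are chosen, we can take $d$ highly divisible. This proves condition (b).

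For condition (c), apply main theorem \ref{MI} to $\cZ=\{Z_0,Z_1,Z_2,Z_3\}$. If $\dim T_0\equiv R\bmod2$, use the subsets $\{Z_0\}$ and $\{Z_0,Z_1,Z_2\}$. Otherwise add $Z_3$ to both. In the ratio of the two determinants, $\delta_\lambda$ and the contribution of $Z_3$ cancel.

By main theorem \ref{MII}, the function $u$ is independent of $\lambda$. Its expansion at infinity begins with $-\langle v_2,\kappa_{01}t_1\rangle/r_0$. So $\langle v_2,\kappa_{01}t_1\rangle$ is independent of $\lambda$.

\subsubsection{Varying $e$ and $n$}
The last statement holds for every $e\geq0$. By Proposition \ref{local}(ii), the sum
\[
\sum_aq^{-an/2}m_a(n),\qquad m_a(n):=\langle v_2,\pr_at_1^\flat\rangle,
\]
is independent of $\lambda$, for every $n\geq1$. As before, we may replace $F_u$ by $1$ in $m_a(n)$. By Theorem \ref{Del}(ii), the sequence $m_a(n)$ is then a linear combination of sequences $\alpha^n$ with $|\alpha|=1$. Distinct geometric progressions are linearly independent. So each $m_a(n)$ is independent of $\lambda$.

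Now take $n=1$. The projection of $h_0\pr_at_1^\flat$ to $U$ is $\frac{\tr(h|\Sym^a)}{a+1}\pr_at_1^\flat$. Since $v_2\in U$, it follows that
\[
\langle v_2,h_0t_1^\flat\rangle=\sum_a\frac{\tr(h|\Sym^a)}{a+1}\,m_a(1)
\]
is independent of $\lambda$. Write $\av$ as an integral over $H_c^m$ and contract the tensors along the cycles of $J$. The left side becomes $\mu_\lambda(h^{-1})$.\qed

\subsection{Proof of Theorem \ref{orth}}\label{prooforth}
Write $\varphi=\varphi_\lambda$ and $\varphi'=\varphi_{\lambda'}$. After conjugation, both map $W\times\mathrm{SU}_2$ into $H_c$. By Deligne's equidistribution theorem \cite[\S3.5]{De80}, the Frobenius classes of $C'$ are dense among the conjugacy classes of $H_c$. We can therefore choose $\gamma_1,\dots,\gamma_m$ in \S\ref{moments} so that:
\begin{enumerate}[(1)]
\item they generate a dense subgroup of $H_c$;
\item an automorphism of $H_c$ fixing their classes fixes every class.
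\end{enumerate}
For (1), the pairs generating a dense subgroup of the semisimple group $H_c^\circ$ contain a nonempty open set, and we add an element of each component. For (2), the outer automorphism group of $H_c$ is finite, and each of its elements moves an open set of classes.

Choose a diagonal $h\in\mathrm{SU}_2$ whose eigenvalue is multiplicatively independent of those of $\varphi(F,1)$ and $\varphi'(F,1)$. For $g\in H_c^m$, consider the tuple of unitary operators
\[
x(g)=\bigl((\varphi(w,1))_{w\in I'},\ \varphi(F,h),\ (g_i\gamma_ig_i^{-1})_i\bigr),
\]
and the tuple $x'(g)$ defined in the same way by $\varphi'$. In a compact group, every power of an element is a limit of large positive powers. So Proposition \ref{momentprop} shows that any product of traces of words in the entries and their inverses has the same integral for $x$ as for $x'$.

By the Stone--Weierstrass theorem, such products span a dense space of continuous functions on the space of unitary tuples modulo simultaneous conjugation. Hence $x$ and $x'$ push Haar measure forward to the same measure on this space. In particular they have the same image. So there are $g\in H_c^m$ and a unitary operator $o$ with $o\,x(1)\,o^{-1}=x'(g)$.

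By (1), $o$ normalizes $H_c$. By (2), it induces a class-preserving automorphism $\alpha$ of $H_\C$. The homomorphisms $\alpha\circ\varphi$ and $\varphi'$ agree on $I$ and on $(F,h)$. By the choice of $h$, they agree on $W$ and on the diagonal torus of $\SL_2$. Two homomorphisms from $\SL_2$ to a reductive group that agree on the diagonal torus are conjugate \cite[Thm.~4.2]{Ko59}. We apply this in the centralizer of $\varphi'(W)$ and absorb the conjugation into $\alpha$.\qed

\subsection{Proofs of the results in \S1.2}
To pass from Theorem \ref{orth} to a general group, we build an orthogonal system on another curve with the same local monodromy. The curve comes from the following form of Hilbert irreducibility.

\begin{quoted}{D}[Drinfeld {\cite[Thm.~2.15, Prop.~2.17]{Dr12}}]\label{Hilbert}
Let $Y$ be a smooth irreducible variety over $k$, let $Y^\circ$ be a dense open subset, and let $\Pi$ be a profinite quotient of $\pi_1(Y^\circ)$ with an open pro-$\ell$ subgroup, where $\ell\neq p$. Given $y\in Y(k)$ and a line in $T_yY$, there is a smooth irreducible curve mapping to $Y$ with the following properties. It has a rational point above $y$ whose tangent space maps onto the given line. The preimage of $Y^\circ$ is nonempty, and its fundamental group maps onto $\Pi$.
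\end{quoted}

\subsubsection{Proof of Theorem \ref{thm1}}
By Lemma \ref{finite}, it suffices to prove that any two parameters $\varphi_\lambda$, $\varphi_{\lambda'}$ are conjugate in $G(\C)$. We may assume that $G\neq1$ and $x\notin X$. After replacing $k$ by the residue field of $x$, we may also assume that $x$ is rational.

Let $Z_G$ be the centre of $G$. Consider the elements of $G$ whose semisimple part $\gamma$ satisfies
\begin{equation}\label{free}
z\gamma\text{ is not conjugate to }\gamma\text{ for any }z\in Z_G\setminus\{1\}.
\end{equation}
They form a nonempty Zariski open set, which meets every coset of $\rho_\lambda(\pi_1(X_{\bar k}))$. By Chebotarev's theorem, $X$ has a closed point $x'$ of large degree $d-1$, prime to $|Z_G|$, whose Frobenius has semisimple part $\gamma$ satisfying \eqref{free}. Put
\[
\widetilde H=G^d\rtimes\mathfrak S_d,\qquad H=\widetilde H/Z_G,
\]
with $Z_G$ embedded diagonally.

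\smallskip
\emph{The representation.} Since $d$ is large, we can choose distinct dominant weights $\mu_1,\dots,\mu_d$ of $G$ as follows. The set is stable under duality, and it contains $0$ and the sum of the positive roots. The restrictions of its members to $Z_G$ generate the character group of $Z_G$ and add up to $0$. Let $V$ be the representation of $\widetilde H$ induced from $V_{\mu_1}\boxtimes\dots\boxtimes V_{\mu_d}$. It is irreducible because the weights are distinct.

The representation $V$ is orthogonal. Indeed, for a dual pair $\mu\neq\mu^*$, the representation of $G^2\rtimes\mathfrak S_2$ induced from $V_\mu\boxtimes V_{\mu^*}$ is $\operatorname{End}(V_\mu)^2$, with the invariant quadratic form $(f,f')\mapsto\tr(ff')$. The exterior product of the self-dual $V_{\mu_i}$ is orthogonal too, since the sign of a self-dual irreducible representation is the value of its central character on a fixed element of $Z_G$. Induction in stages gives the claim.

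An element of $\widetilde H$ acting on $V$ by a scalar must lie in $Z_G^d$, say $(z_1,\dots,z_d)$. Compare two summands of $V|_{G^d}$ that differ by exchanging the weights $0$ and $\mu$ in positions $i$ and $i'$. We find $\mu(z_i)=\mu(z_{i'})$. So the element is diagonal, and then it acts trivially. Thus $H$ is an irreducible subgroup of $\OO(V)$ with trivial centre.

\smallskip
\emph{The curve.} Let $Y=\Sym^d\overline X$, and let $Y^\circ$ be the locus of reduced divisors in $X$. The system $\rho_\bullet$ induces a compatible system $\pi_1(Y^\circ)\to\widetilde H(\Qb_\ell)$ with geometrically dense image. Near the rational point $x+x'$, the variety $Y$ is \'etale locally $\overline X\times\Sym^{d-1}X$. Apply Theorem \ref{Hilbert} at this point, with a line projecting onto $T_x\overline X$. For $\Pi$ take the image of $\pi_1(Y^\circ)$ in $\widetilde H(\Qb_\ell)\times\Gal(\F_{q^2}/\F_q)$, for one $\lambda$. We obtain a curve $C\to Y^\circ$ and a point $c\in\overline C(k)$.

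The geometric monodromy group on $C$ is normal in $\widetilde H$ with abelian quotient, so it has index at most $2$. The second factor of $\Pi$ excludes index $2$. Hence we have a dense $\widetilde H$-compatible system on $C$. The first projection identifies the local field at $c$ with the local field at $x$, and the parameters at $c$ are
\[
\widetilde\varphi_\lambda=(\varphi_\lambda,\nu):W\times\SL_2\to G\times(G^{d-1}\rtimes\mathfrak S_{d-1})\subset\widetilde H.
\]
Here $\nu$ is trivial on $I\times\SL_2$, and $\nu(F)=(\gamma,1,\dots,1)\sigma$ for a cycle $\sigma$ of length $d-1$. By Theorem \ref{orth}, the images of $\widetilde\varphi_\lambda$ and $\widetilde\varphi_{\lambda'}$ in $H$ differ by a class-preserving automorphism $\alpha$.

\smallskip
\emph{Removing $\alpha$.} For each semisimple $g\in H^\circ$, the element $\alpha(g)$ is $H^\circ$-conjugate to a permutation of $g$. Since $H^\circ$ is irreducible, one permutation works for all $g$. An automorphism of a connected semisimple group that fixes all its characters is inner. So, after composing with an inner automorphism of $H$, we may assume that $\alpha$ is the identity on $H^\circ$.

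Then $\alpha(\sigma)=z\sigma$, where $z$ centralizes $H^\circ$ and so comes from $Z_G^d$. Apply $\alpha$ to the semisimple element $g=(\gamma,\nu(F))$. For a suitable lift $(z_1,\dots,z_d)$ of $z$, the elements $zg$ and $g$ are conjugate in $\widetilde H$. The conjugating permutation commutes with $\sigma$, so it fixes the first index. Hence $z_1\gamma$ and $z_2\cdots z_d\gamma$ are conjugate to $\gamma$. By \eqref{free}, $z_1=z_2\cdots z_d=1$. Therefore $z\sigma=y\sigma y^{-1}$ for some $y\in Z_G^d$, and $\alpha$ is conjugation by $y$ on $H^\circ\langle\sigma\rangle$. This subgroup contains the image of the parameter.

It follows that $\widetilde\varphi_{\lambda'}$ is conjugate in $\widetilde H$ to $\chi\widetilde\varphi_\lambda$, for a homomorphism $\chi:W\to Z_G$. Again the conjugating permutation fixes the first index. So $\chi\nu$ is conjugate to $\nu$. This forces $\chi(I)=1$, and $\chi(F)^{d-1}=1$ by \eqref{free}. As $d-1$ is prime to $|Z_G|$, we get $\chi=1$. The first components show that $\varphi_{\lambda'}$ and $\varphi_\lambda$ are conjugate in $G$.\qed

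\subsubsection{Proof of Corollary \ref{cor1}}
Assertion (i) is immediate. For (ii), let $\sigma\in\Gal(\Qb/E)$ and fix $\lambda$. If we replace the member $\rho_{\lambda\sigma}$ by $\rho_\lambda$, we still have a dense $G$-compatible system. Apply Theorem \ref{thm1} to it. We find that $\lambda(r,N)$ and $\lambda\sigma(r,N)$ are conjugate, so $(r,N)$ and $\sigma(r,N)$ are conjugate.\qed

\subsection{Final remarks}
\begin{enumerate}[(1)]
\item The expectation in \cite[Remark 5.1.12]{XY26} also allows crystalline companions. We have not proved that case. It would require versions of \S\ref{sec2} and Proposition \ref{local} for overconvergent $F$-isocrystals.
\item Density cannot simply be dropped from Theorem \ref{thm1}. The homomorphisms \eqref{example} extend to $\pi_1(\mathbb G_m)$, where they have the same Frobenius classes and nonconjugate local monodromy at $0$.
\item Theorem \ref{GT} depends on the classification of finite simple groups.
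\item The proof does not apply to number fields. It uses products of the curve with itself and graphs of the Frobenius endomorphism.
\end{enumerate}

\end{document}
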